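\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\E}{\mathbb E}
\newcommand{\hs}[1]{\|#1\|_{\mathrm{hs}}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fe}{\mathfrak e}
\newcommand{\cc}{\mathsf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\beps}{\boldsymbol\varepsilon}

\begin{document}
\title{Beyond universality for 1d and 2d block band matrices:\\ the sine process in a Gaussian coordinate}
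\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Hermitian Gaussian matrices made of $W\times W$ blocks, indexed by $[1,n]^d\cap\mathbb Z^d$, with variances $J=W^{-1}+\beta\Delta W^{-2}$. M.~and T.~Shcherbina proved that for $d=1$ the second correlation function tends to that of the GUE if first $W\to\infty$ and then $n\to\infty$ with $\beta\ge Cn\log^2n$. For $d=1,2$ we find all bulk correlation functions to second order in $1/g$, where $g=\beta n^{d-2}$ is the conductance. The estimates are uniform in $W$ and hold for separations up to and beyond the Thouless energy. To this order the spectrum is the sine process read in an independent Gaussian coordinate, whose covariance is given by a spectral determinant of $\Delta$. For $d=1$ we need only $\beta\gg n$, with no logarithmic margin. For $d=2$ we need $\beta\ge n^\kappa$ with some $\kappa>0$.
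\end{abstract}

\section{Introduction}

Random band matrices (RBM) are among the simplest models in which the local eigenvalue statistics depend on the geometry. For $N\times N$ matrices of band width $W$ in dimension one, Fyodorov and Mirlin \cite{FM} predicted GUE statistics for $W^2\gg N$ and Poisson statistics for $W^2\ll N$.

The starting point of this paper is \cite{SS18}. There the GUE limit of the second correlation function was proved for the sigma-model approximation of 1d block RBM, for energies $|E|<\sqrt2$ and $\beta\ge Cn\log^2n$. The same authors \cite{SS21} later removed the approximation, assuming $W\ge Cn\log^5n$. Universality of all correlation functions is now known for $W\ge N^{1/2+\epsilon}$ in $d=1$ \cite{YY,ER} and for $W\ge N^\epsilon$ in $d=2$ \cite{DYYY}. On the other side of the transition there are localization \cite{Dr} and Poisson statistics \cite{FZ}. Ghosal and Remy \cite{GR} proved quantum unique ergodicity for $W^2\gg N$ without a logarithmic margin. They also constructed the limit at $W^2\asymp N$, and showed that it has the sine and Poisson processes as endpoints.

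These works identify limits. The physics literature also describes how the geometry shows itself before the limit, through the eigenvalues of the diffusion operator. The smooth part of the pair correlation was computed by Altshuler and Shklovskii \cite{AS}, the first correction to the sine kernel by Kravtsov and Mirlin \cite{KM}, and the damping of the oscillations by Andreev and Altshuler \cite{AA}. A description of level correlations by a Gaussian phase appears in \cite{KT}. Erd\H os and Knowles \cite{EK} proved the Altshuler--Shklovskii formulas for RBM after smoothing on scales far above the level spacing. Our aim is to obtain the second-order behaviour of every correlation function at the resolution of single levels, down to the threshold $\beta\gg n$ when $d=1$.

Let $\Lambda=[1,n]^d\cap\mathbb Z^d$, $V=n^d$, $N=VW$, and let $\Delta$ be the Neumann or periodic Laplacian on $\Lambda$. Let $H$ be the complex Hermitian $N\times N$ matrix with independent (up to symmetry) centred Gaussian entries, circularly symmetric off the diagonal, whose variance in the block $(j,k)$ is $J_{jk}$, where
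\begin{equation}\label{J}
J=1/W+\beta\Delta/W^2,\qquad 0<\beta\le W/4d .
\end{equation}
The sigma-model approximation is the limit $W\to\infty$ with $n,\beta$ fixed. Ordinary RBM correspond to $\beta\asymp W$.

Fix $E\in(-2,2)$ and put $\rho(E)=\sqrt{4-E^2}/2\pi$. Let $\mu_p$, $1\le p<V$, be the nonzero eigenvalues of $-\Delta$, and set
\begin{equation}\label{gam}
g=\beta n^{d-2},\qquad \gamma_p=2\pi\rho(E)^2n^d\beta\mu_p .
\end{equation}
For $d\le2$ we have $\min\gamma_p\asymp g$ and $\sum\gamma_p^{-l}\asymp g^{-l}$ for $l\ge2$. Thus $g$ is the Thouless energy in units of the level spacing. Let $X$ be the smooth centred Gaussian process with $X(0)=0$ and
\begin{equation}\label{X}
\E\,(X(\xi)-X(\xi'))^2=\frac1{2\pi^2}\sum_{p\ge1}\log\Big(1+\frac{(\xi-\xi')^2}{\gamma_p^2}\Big).
\end{equation}
Define, with diagonal entries $1+X'(\xi_i)$,
\begin{equation}\label{Rk}
\mathsf R_k(\xi_1,\dots,\xi_k)=\E\det\bigg\{\frac{\sin\pi\big(\xi_i-\xi_j+X(\xi_i)-X(\xi_j)\big)}{\pi(\xi_i-\xi_j)}\bigg\}_{i,j=1}^k .
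\end{equation}
We unfold the eigenvalues by their mean counting function, replacing $\lambda_i$ by $\bar N(\lambda_i)-\bar N(E)$, where $\bar N(\lambda)=\E\#\{i:\lambda_i\le\lambda\}$. Let $R_k$ be the $k$-th correlation function of the unfolded points.

\begin{theorem}\label{t:1}
Fix $E\in(-2,2)$, $k\ge1$, $A\ge1$, $\kappa>0$ and $\varphi\in C_c^\infty(\mathbb R^k)$. There are $c,C>0$ with the following property. Let $d=1$, or let $d=2$ and $\beta\ge n^\kappa$. Suppose that $g_*:=\min\{g,n^A\}\ge C$. Then for all $W\ge4d\beta$ and all $\xi^0\in\mathbb R^k$ with $|\xi^0_i|\le g_*^{1+c}$,
\begin{equation}\label{main}
\Big|\int\varphi(\xi-\xi^0)\big(R_k(\xi)-\mathsf R_k(\xi)\big)\,d\xi\Big|\le C g_*^{-2-c}.
\end{equation}
\end{theorem}

The constants do not depend on $W$, so (\ref{main}) covers the sigma-model limit as well as ordinary RBM. The function (\ref{Rk}) has a simple meaning. Pull back an independent sine process by the map $\xi\mapsto\xi+X(\xi)$, which is increasing in our window with overwhelming probability. The resulting kernel is that of (\ref{Rk}) multiplied by $1+O((\xi_i-\xi_j)^2\sup(|X'''|+|X''|^2))$, and this factor affects only the order $g^{-3}$.

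Write $R_k^{\sin}$ for (\ref{Rk}) with $X=0$. The leading order of Theorem \ref{t:1} extends \cite[Theorem 1.4]{SS18} to all $k$, the whole bulk, all $W$ and all $\beta\gg n$.

\begin{corollary}\label{c:1}
Let $n\to\infty$, with $\beta/n\to\infty$ if $d=1$ and $\beta\ge n^\kappa$ if $d=2$. Then for every $E\in(-2,2)$ all correlation functions of the points $N\rho(E)(\lambda_i-E)$ converge weakly to $R_k^{\sin}$, uniformly in $W\ge4d\beta$.
\end{corollary}

The next order is explicit.

\begin{corollary}\label{c:2}
In the setting of Theorem \ref{t:1} let $g\le n^A$ and $a=\sum\gamma_p^{-2}$. In the sense of (\ref{main}), for bounded $\xi$ and every $k$,
\begin{equation}\label{KM}
R_k(\xi)=R_k^{\sin}(\xi)+\frac a{4\pi^2}\,\frac{d^2}{d\lambda^2}\Big(\lambda^kR_k^{\sin}(\lambda\xi)\Big)\Big|_{\lambda=1}+O(g^{-2-c}).
\end{equation}
In the same sense, for $s=\xi_1-\xi_2$ with $|s|\le g^{1+c}$,
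\begin{equation}\label{AA}
R_2=1-\frac1{2\pi^2s^2}+\frac1{2\pi^2}\Re\sum_{p\ge1}\frac1{(\gamma_p+is)^2}
+\frac{\cos2\pi s}{2\pi^2s^2}\prod_{p\ge1}\Big(1+\frac{s^2}{\gamma_p^2}\Big)^{-1}+O(g^{-2-c}).
\end{equation}
\end{corollary}

For $k=2$ the correction in (\ref{KM}) is $a\pi^{-2}\sin^2\pi s$, as predicted in \cite{KM}, and (\ref{AA}) is the formula of \cite{AA}. For the Neumann chain of \cite{SS18} we have $a\pi^{-2}\sim\frac2{45}(n/\tilde\beta)^2$ with $\tilde\beta=(2\pi\rho(E))^2\beta$. So the rate of convergence is exactly $(n/\beta)^2$. The GUE formula for $R_2-1$ is accurate to $o(s^{-2})$ when $s\ll g$, and fails at $s\asymp g$.

\begin{remark}
Our estimates are tested against smooth functions on the scale of the level spacing; we do not prove pointwise bounds. The exponent $c$ is small. The cutoff $n^A$ matters only if $\beta$ grows faster than every power of $n$. We expect the same description for $d=3$, and for $d=2$ with smaller $\beta$, but we do not prove it.
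\end{remark}

The proof does not use supersymmetry. We add a GUE component slightly weaker than the Thouless energy, expand the determinantal formula of \cite{BH,Jo}, and remove the component by high-order extrapolation. The last step is a relative of the reverse heat flow of \cite{EPRSY}. The idea of controlling it by eigenvector equidistribution comes from \cite{XYYY,YY}. The resolvent estimates must be free of factors $W^\epsilon$ and $\log n$, so we prove them here. We use the characteristic flow of \cite{SW,DY,YY}, traceless observables as in \cite{CES,ER}, and an induction with growing moments as in \cite{CMS}. A commutator identity (Section \ref{s:5}) closes the flow on products of two resolvents and replaces the loop hierarchy of \cite{YY}.

The paper is organized as follows. Section \ref{s:2} states the two resolvent estimates, and Section \ref{s:3} contains the extrapolation. In Section \ref{s:4} we prove Theorem \ref{t:1} and its corollaries modulo these estimates, which are proved in Sections \ref{s:5} and \ref{s:6}.

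\subsection{Notation}
From now on $g$ stands for $g_*$. We use only that $g$ is large, $g\le\beta n^{d-2}$ and $g\le n^A$. In particular $W\ge g$ and $g/N\le n^{-2}\le g^{-2/A}$. Moreover,
\begin{itemize}
\item $\|\cdot\|$ and $\hs\cdot$ are the operator and Hilbert--Schmidt norms;
\item $P_j$ is the projection on the block $j$, and $P_j^\circ=P_j-V^{-1}I$;
\item for $f\in\mathbb C^\Lambda$ we put $F=\sum f_jP_j$, $\av f=V^{-1}\sum f_j$ and $f'\cdot f=\sum f_j'f_j$; the product $f'f$ is pointwise, and $e_j$ are the coordinate vectors;
\item $a,b$ denote \emph{random} sites, independent of all matrices and each uniformly distributed, with an arbitrary joint law; the $L^p$ norm $\|\cdot\|_p$ includes the average over them;
\item $Y\prec y$ means $\|Y\|_p\le C_{p,\epsilon}g^\epsilon y$ for all $p,\epsilon>0$, and $D$ is an arbitrarily large constant.
\end{itemize}

\section{Resolvent estimates}\label{s:2}

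Fix $\delta\in(0,1/2]$, let $0\le\tau\le g^{1-\delta}$, and let $\Pi$ be the $V\times V$ matrix with entries $1/V$. Denote by $H^\tau$ the Gaussian matrix with variances $S/W$, where
\begin{equation}\label{S}
S=(1-\tau/N)\,WJ+(\tau/N)\,\Pi .
\end{equation}
The matrix $S$ is symmetric and stochastic, $S_{jj}\ge1/3$, and $0\le S\le I$. Put $\cL=W(I-S)$ and $\cL(f)=\bar f\cdot\cL f$. The eigenvalues of $\cL$ are denoted by $l_0=0$ and $l_p$, $p\ge1$.

Let $\cH_t$ be the Hermitian Brownian motion whose entries in the block $(j,k)$ have variance $tS_{jk}$. Then $\cH_W/W$ has the law of $H^\tau$. We consider points $(t,m)$ with $|\Im m|\ge\vartheta$, $|m|\le1/\vartheta$ and $t|m|^2<W$, where $\vartheta>0$ is arbitrary but fixed. Set
\begin{gather*}
\zeta=-W/m-tm,\qquad G=(\cH_t-\zeta)^{-1},\qquad h=W-t|m|^2\asymp|\Im\zeta|,\\
M=Vh,\qquad \ell=\min\{n,(1+\beta/h)^{1/2}\},\qquad r=1/(h\ell^d),\\
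m_j=\Tr P_jG,\qquad\eps_j=m_j-m,\qquad\beps=\sum(S\eps)_jP_j,\qquad\Psi_j=\hs{P_j|G|P_j}.
\end{gather*}
Here $M$ is the height of $\zeta$ in level spacings and $\ell$ is the diffusion length. At fixed $t$, the value $m$ is an analytic function of $\zeta$, since $W+\zeta m+tm^2=0$. At fixed $m$, It\^o's formula gives
\begin{equation}\label{ito}
dG=-G\,d\cH\,G+G\beps G\,dt,\qquad G_0=m/W .
\end{equation}
The quadratic variation of $\Tr(Y\,d\cH)$ has rate $\sum S_{jk}\hs{P_jYP_k}^2$. For a second point $(t,m')$, whose quantities carry primes, put
\begin{equation}\label{T}
T_{jk}=\Tr P_jGP_kG',\qquad\Theta=mm'(W-tmm'S)^{-1},\qquad\cE=T-\Theta .
\end{equation}
Elementary bounds on $r$ and $\Theta$ are collected in the Appendix.

The Ward identity $GG^*=\Im G/\Im\zeta$ and H\"older's inequality give
\begin{equation}\label{ward}
\hs{P_jG}^2\le\frac{C|m_j|}h,\quad\hs{P_jGP_k}^2\le\Psi_j\Psi_k,\quad\|P_j|G|^{1/2}\|^2\le\Psi_j,\quad\|P_jG\|^2\le\frac{C\Psi_j}h .
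\end{equation}
For $B\ge1$ with $h\le W/2$ and $Bh\le3W/4$, let $G^{(B)}$ be the resolvent at the same time, with $m$ replaced by the positive multiple of $m$ for which $h$ becomes $Bh$. Then $|\zeta-\zeta^{(B)}|\le C(B-1)h$, and the spectral theorem gives
\begin{equation}\label{mono}
\begin{gathered}
C^{-1}|G^{(B)}|\le|G|\le CB|G^{(B)}|,\qquad|\Im G|\le CB|\Im G^{(B)}|,\\
|G|\le C\sum_{0\le i<I}|\Im G^{(2^i)}|+C|G^{(2^I)}| .
\end{gathered}
\end{equation}

Finally, put $u=t/W$ and $Z_j=1+\zeta m_j/W+um_j\sum_kS_{jk}m_k$. Gaussian integration by parts in $\Tr P_j\cH G=W+\zeta m_j$ gives, for smooth $\Phi(\cH_t)$,
\begin{equation}\label{ibp}
\E\,Z_j\Phi=u\,\E\,\partial_{Y_j}\Phi,\qquad Y_j=\sum_kS_{jk}P_kGP_j .
\end{equation}
Here $\partial_Y$ is the complex linear derivative in the direction $Y$, so that $\partial_YG'=-G'YG'$. By (\ref{ward}), $|\partial_{Y_j}m_i'|\le\Psi_i'(\Psi_j\Psi_j')^{1/2}\sum_kS_{jk}(\Psi_k\Psi_k')^{1/2}$. Also
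\begin{equation}\label{dyson}
(1-um^2S)\eps=-mZ+um\,\eps\,(S\eps).
\end{equation}
The inverse of $1-um^2S$ is bounded on every $\ell^p(\Lambda)$, by a Neumann series in $S-I/3$.

\begin{proposition}\label{p:1}
Let $\cc=\min\{\delta,1/5\}$. For all $p,\epsilon>0$, all $M\ge M_0(p,\epsilon)$ and $h'\asymp h$,
\[
\|\Psi_a\|_p\le M^\epsilon r^{1/2},\qquad\|\eps_a\|_p\le Cr^{2/3},\qquad\|\cE_{ab}\|_p\le Cr^{1+\cc}.
\]
\end{proposition}

\begin{proposition}\label{p:2}
For every $\alpha>0$ and any two points with $M,M'\ge g^\alpha$,
\[
\hs{|G|^{1/2}P_a^\circ|G'|^{1/2}}^2+|\Tr P_a^\circ G|^2\prec g^{-1+\alpha}.
\]
\end{proposition}

\section{Reduction to Gaussian divisible matrices}\label{s:3}

Put $x_i=N(\lambda_i-E)$, and let $r_k$ be the correlation functions of these points for $H=H^0$. A \emph{test function} is a function $\phi$ on $\mathbb R^k$ whose derivatives are all $O(1)$, supported in a ball of radius $O(1)$ at distance $O(g^{1+\delta})$ from the origin. Let $F_\phi$ be the sum of $\phi(x_{i_1},\dots,x_{i_k})$ over distinct indices.

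\begin{lemma}\label{l:ext}
We have $F_\phi(H^\tau)\prec1$. There is $K=K(k,\delta)$ such that, with $\tau_i=ig^{1-\delta}/K$ and $b_i=(-1)^{i-1}\binom Ki$,
\[
\E F_\phi(H)=\sum_{i=1}^Kb_i\,\E F_\phi(H^{\tau_i})+O(g^{-4}).
\]
\end{lemma}

\begin{proof}
Let $G(z)=(\cH_W-WE-z/V)^{-1}$, so that $V^{-1}\Tr G(z)=\sum(x_i-z)^{-1}$. We apply the Helffer--Sj\"ostrand formula in each variable. It writes $F_\phi$ as a combination of integrals of products of at most $k$ such traces. The weights are supported in sets of bounded measure with $|\Im z_i|\le1$, and vanish on the real axes to any prescribed order.

Let $G^\sharp=G(\Re z+ig^\alpha)$. Then $|G(z)|\le Cg^\alpha|\Im z|^{-1}|G^\sharp|$ and $|G(z)-G^\sharp|\le Cg^\alpha V^{-1}|G(z)||G^\sharp|$. Also $V^{-1}\hs{G^\sharp}\prec1$ by Proposition \ref{p:1}. Combining these with Proposition \ref{p:2}, we get, up to factors $g^{C\alpha}|\Im z\,\Im z'|^{-1}$,
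\begin{align*}
V^{-1}|\Tr G(z)|+V^{-1}\hs{|G(z)|^{1/2}|G(z')|^{1/2}}&\prec1,\\
|\Tr P_a^\circ G(z)|+\hs{|G(z)|^{1/2}P_a^\circ|G(z')|^{1/2}}&\prec g^{-1/2}.
\end{align*}
Since $\alpha$ is arbitrary, $F_\phi\prec1$.

The variances are affine in $\tau$, and $WJ-\Pi=(I-\Pi)WJ(I-\Pi)$. Hence $\partial_\tau^K\E F_\phi=\E\,\mathcal G^KF_\phi$, where
\[
\mathcal G=-\frac1{2V}\sum_{j,l}WJ_{jl}\sum_{x,y}(P_j^\circ)_{xx}(P_l^\circ)_{yy}\frac{\partial^2}{\partial\cH_{xy}\partial\cH_{yx}} .
\]
The weights $WJ_{jl}/V$ form a probability law with uniform marginals. Applying $\mathcal G^K$ to a product of traces gives averages of products of traces $\Tr GB_1GB_2\cdots$. Altogether $2K$ of the $B$'s are of the form $P_a^\circ$, and at most $k$ equal $V^{-1}I$. A trace with at least two $B$'s is bounded by the product of the norms $\hs{|G|^{1/2}B_i|G|^{1/2}}$, and traces with one $B$ were bounded above. Thus $|\partial_\tau^K\E F_\phi|\le Cg^{-K+C_kK\alpha}$.

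The $K$-th finite difference with step $\tau_1$ is therefore $O(g^{-K\delta+C_kK\alpha})$. Take $\alpha=\delta/2C_k$ and $K\ge8/\delta$.
\end{proof}

Let $\delta\le1/4A$. Fix $\chi\in C_c^\infty(\mathbb R)$ with integral one and sufficiently many vanishing moments, and put $\chi_\delta(v)=g^{-\delta}\chi(g^{-\delta}v)$.

\begin{lemma}\label{l:shift}
Let $\phi_v$ be $\phi$ translated by $v$ in all variables. Then
\[
\E F_\phi(H^\tau)=\int\chi_\delta(v)\,\E F_{\phi_v}(H^\tau)\,dv+O(g^{-4}).
\]
Moreover, $r_1^{(j)}(x)=O(V^{-j/2})$ for $|x|\le g^{1+2\delta}$ and $j\ge0$.
\end{lemma}

\begin{proof}
The diagonal entries of $H^\tau$ are independent, with variances of order $1/W$. Hence $H^\tau=H'+N^{-1}\mathsf z I$, where $\mathsf z$ is a centred Gaussian of variance $\asymp V$, independent of $H'$. Differentiating its density gives $\partial_v^j\E F_{\phi_v}\prec V^{-j/2}$. Since $V^{1/2}\ge g^{2\delta}$, Taylor's formula proves the first claim. The same decomposition gives $|r_1^{(j)}(x)|\le C_jV^{-j/2}\,\E\,\Im\sum(x_i-x-i\sqrt V)^{-1}$, and Proposition \ref{p:1} bounds the expectation.
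\end{proof}

\section{Proof of Theorem \ref{t:1}}\label{s:4}

Let $\tau$ be one of the $\tau_i$, and put
\[
\omega=\pi\rho(E),\qquad\eta=2\omega\tau,\qquad\hat\gamma_p=\gamma_p/\rho(E),\qquad\hat\gamma_0=0 .
\]
The symbol $\fe$ denotes quantities of size $O(g^{-c_1+C\delta})$. Here $c_1=\min\{1/5,2/A\}$, the constant $C$ depends only on $k$, and $\delta$ is small in terms of $k$ and $A$.

\subsection{Fluctuations at the Thouless scale}

The matrix $H^\tau$ is the sum of $\cH_t/W$ and an independent GUE matrix with entry variance $\tau/N^2$. Here $t=W(1-\tau/N)$, and $\cH_t$ is built from $S=WJ$. For this $S$, Proposition \ref{p:1} holds with $\cc=1/5$.

Let $a_i$ be the eigenvalues of $N(\cH_t/W-E)$ and $\fm(z)=\sum(a_i-z)^{-1}$. Let $m(z)$ correspond to $\zeta=WE+z/V$, and put $\eps(z)=\fm(z)-m(z)$, which is $\av\eps$. We work in
\[
\Omega=\{|\Re z|\le g^{1+2\delta},\ \omega\tau/4\le\Im z\le4\omega\tau\}
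\]
and in its conjugate; all estimates also hold in slightly larger regions. In $\Omega$ we have $r\asymp1/\tau$ and $m(z)=-E/2+i\omega+\fe$.

Average (\ref{ibp}) and (\ref{dyson}) over $j$, and write $\partial$ for the derivative in the direction $\av Y$ at the point $z$. Then
\[
(1-um^2)\eps(z)=-m\av Z+O_\prec(\tau^{-4/3}),\qquad
\partial\eps(z')=-\partial_{z'}\,V^{-1}\sum S_{jk}T_{jk}(z,z').
\]
By Proposition \ref{p:1} and Cauchy's formula, we may replace $T$ by $\Theta$ in the last expression at the cost $O_\prec(\tau^{-11/5})$. With $m'=m(z')$,
\[
V^{-1}\sum S_{jk}\Theta_{jk}=\sum_{p\ge0}\frac{1-l_p/W}{(z-z')/(m-m')+uVl_p},\qquad l_p=\beta\mu_p .
\]
If $z'\in\Omega$, this is $O(1/W)$ and analytic on the scale $N$, so its derivative is $O(1/WN)$. In the opposite half-plane we have $m-m'=2i\omega+\fe$. There the factor $1-l_p/W$ changes the derivative by $O(1/N\tau)$, by (\ref{A3}). Hence, for $z,z'\in\Omega$,
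\begin{equation}\label{deps}
\partial\eps(z')=O_\prec(\fe\tau^{-2}),\qquad
\partial\eps(\bar z')=-2i\omega\sum_{p\ge0}(z-\bar z'+i\hat\gamma_p)^{-2}+O_\prec(\fe\tau^{-2}).
\end{equation}
The derivative of $\av{\eps\,S\eps}$ is $O_\prec(r^{2/3}r^{3/2})$. So $\partial\av Z$ and $\partial\overline{\av Z}$ are $O_\prec(\tau^{-2})$, and (\ref{ibp}) with $\Phi=|\av Z|^{2p}/\av Z$ gives $\av Z\prec1/\tau$. Thus
\begin{equation}\label{stein}
\eps(z)\prec1/\tau,\qquad\E\,\eps(z)\Phi=\frac{1+\fe}{2i\omega}\,\E\,\partial\Phi+\fe\,\tau^{-1}\|\Phi\|_2 .
\end{equation}

With probability $1-O(g^{-D})$ we have $\sup_\Omega|\eps|\le g^\delta/\tau$ and
\begin{equation}\label{count}
\#\{i:|a_i-x|\le y\}\le Cy\qquad(|x|\le g^{1+2\delta},\ y\ge\tau).
\end{equation}
For (\ref{count}), apply Proposition \ref{p:1} at dyadic heights; the failure probabilities are summable. The complement of this event is negligible because $F_\phi\prec1$.

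On the event, $\tau\fm'=\fe$ in $\Omega$. So for $|x|\le Cg^{1+\delta}$ the equation $z=x+\tau\fm(z)$ has a unique solution $z_x\in\Omega$. Put $\varrho(x)=\Im\fm(z_x)/\pi$, and put $\varrho(x)=\rho(E+x/N)$ off the event. Let $z_x^0$ solve the same equation with $m$ in place of $\fm$. By the semigroup property of the semicircle law, $\Im m(z_x^0)=\pi\rho(E+x/N)$. Comparing the two equations, and using (\ref{stein}) with $\Phi=1$, we get
\begin{equation}\label{rho}
\varrho(x)=\rho(E+x/N)+\pi^{-1}\Im\eps(z_x^0)+\fe/\tau,\qquad
\bar\varrho_\tau(x):=\E\varrho(x)=\rho(E+x/N)+\fe/\tau .
\end{equation}
These functions and estimates extend analytically to a complex neighbourhood of width $\asymp\tau$.

\subsection{The conditional kernel}

Given the $a_i$, the points $x_i$ form a determinantal process \cite{BH,Jo} with kernel
\[
K(x,y)=\frac1{(2\pi i)^2\tau}\oint dz\int dw\,\frac{e^{f_y(w)-f_x(z)}}{w-z},\qquad
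f_x(z)=\frac{(z-x)^2}{2\tau}+\sum_i\log(z-a_i).
\]
The $z$-contour encircles the $a_i$ counterclockwise, and the $w$-contour is an upward vertical line disjoint from it. We have $f_x'(z_x)=0$, and $\theta_x:=-\Im f_x(z_x)$ satisfies $\theta'=\pi\varrho$.

\begin{lemma}\label{l:K}
Put $s=y-x$. After a conjugation that preserves determinants,
\[
K(x,y)=\frac{\sin(\theta_y-\theta_x)}{\pi s}+\frac1\pi\Im\Big(e^{-i(\theta_x+\theta_y)}\mathsf a(x,y)\Big)+\frac{\fe\,(1+|s|)}{\tau^2},
\qquad\mathsf a=\frac1{s+i\eta}+\frac\fe\tau ,
\]
where $\mathsf a$ is analytic on the scale $\tau$.
\end{lemma}

\begin{proof}
Following \cite{Jo}, apply $\partial_w+\partial_z$ to the integrand. This gives
\[
sK(x,y)=\frac1{(2\pi i)^2\tau}\oint\!\!\int e^{f_y(w)-f_x(z)}B(w,z)\,dw\,dz,\qquad B=1-\tau\frac{\fm(w)-\fm(z)}{w-z}.
\]
There is no longer a pole at $w=z$. We take the horizontal lines through $z_x,\bar z_x$ and the vertical line through $z_y$.

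On a horizontal line, $\Re(f_x(z_x+v)-f_x(z_x))\ge v^2/4\tau$. Inside $\Omega$ this follows from $\tau f_x''=1+\fe$. Outside $\Omega$, the difference equals $v^2/2\tau+\sum(\log(1+vq_i)-vq_i)$ with $q_i=(z_x-a_i)^{-1}$. By (\ref{count}), the real part of this sum is at least $-C|v|\log(|v|/\tau)$.

On the vertical line, $\Re f_y$ is a concave function of $(\Im w)^2$ with its maximum at $z_y$. Together with $\tau f_y''=1+\fe$ in $\Omega$, this gives $\Re(f_y(w)-f_y(z_y))\le-(|\Im w|-\Im z_y)^2/C\tau$.

By (\ref{count}), $B$ is polynomially bounded in $g,|z|,|w|$ when $|\Im w|\ge1$. For $|\Im w|<1$, each $|e^{f_y(w)}/(w-a_i)|$ is at most a constant times its value at $\Im w=1$. So only the segments of half-length $\tau^{2/3}$ around the saddles matter. Conjugating by $\exp\Re f_x(z_x)$, we get
\[
sK=\pi^{-1}\Im\big(-e^{-i(\theta_y-\theta_x)}A_++e^{-i(\theta_x+\theta_y)}A_-\big)+O(g^{-D}).
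\]
Here $A_+$ and $A_-$ are the normalized local integrals at $(z_y,z_x)$ and $(z_y,\bar z_x)$. They are analytic in $x,y$ on the scale $\tau$. The remainder bound persists for complex $y$ within distance one, so it may be differentiated.

In $\Omega$ we have $f^{(j)}=\fe\tau^{1-j}$ for $j\ge3$, and $B=1+\fe$ on $\Omega^2$. Laplace's method gives
\[
A_+=\frac{B(z_y,z_x)}{\sqrt{B(z_x,z_x)B(z_y,z_y)}}+\frac\fe\tau,\qquad
A_-=B(z_y,\bar z_x)+\fe=\frac s{s+i\eta}+\fe .
\]

We claim that $A_-(x,x)=0$ and $A_+(x,x)=1$ up to $O(g^{-D})$. For $x=y$ the integrand is $\tau(\partial_w+\partial_z)[e^{f(w)-f(z)}/(w-z)]$, which proves the claim for $A_-$. For $A_+$, deform $f$ linearly to its quadratic Taylor polynomial, in the direction $\psi$ say. The derivative of the integrand along the deformation is
\[
\tau(\partial_w+\partial_z)\Big[e^{f(w)-f(z)}\,\frac{\psi(w)-\psi(z)}{w-z}\Big].
\]
The bracket is regular at $w=z$, so only boundary terms remain. For quadratic $f$ the value is $1$.

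The leading term of $A_+$ is symmetric in $x,y$ and equals $1$ on the diagonal. Cauchy's estimates therefore give $(A_+-1)/s=\fe(1+|s|)/\tau^2$ and $A_-/s=(s+i\eta)^{-1}+\fe/\tau$, after the negligible diagonal errors are removed.
\end{proof}

\subsection{Averaging the determinant}

Fix $x_1,\dots,x_k$ and write $s_{ij}=x_j-x_i$. We shall use the following observation. If a cycle of a permutation has a step of length $|s|$, it has another step of length at least $|s|/k$. The kernel on that step is $O(g^{C\delta}/(1+|s|))$. Hence errors $\fe(1+|s|)/\tau^2$ in the entries change the determinant by $\fe/\tau^2$. For the same reason,
\begin{equation}\label{second}
\text{the first two derivatives of }\ v\mapsto\det\Big\{\frac{\sin\pi s_{ij}v_{ij}}{\pi s_{ij}}\Big\}\ \text{ are }O((1+|v|)^k),
\end{equation}
uniformly in the points.

Let $K_\theta$ be the kernel of Lemma \ref{l:K} without error terms and with $\mathsf a=(s+i\eta)^{-1}$. Put
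\[
\Phi[\theta]=\frac1{2\pi}\int_0^{2\pi}\det\{K_{\theta+\psi}(x_i,x_j)\}\,d\psi .
\]
By Lemma \ref{l:shift}, we may translate all the points by $v$ and integrate against $\chi_\delta(v)$. Expand the determinant into terms with definite powers of $e^{\pm i(\theta_x+\theta_y)}$. A term of total power $l\ne0$ is $e^{2il\omega v}$ times a function whose $j$-th derivative in $v$ is $O(g^{-j\delta})$, so its integral is $O(g^{-D})$. Terms of total power zero contain either no factor $\mathsf a$ or at least two. Thus we may replace $\det K$ by $\Phi[\theta]$, with error $\fe/\tau^2$.

Let $U_{ij}$ be $\tau$ times the mean value of $\varrho-\bar\varrho_\tau$ over $[x_i,x_j]$. Then $\Phi[\theta]$ is a function $\Phi(U)$. By (\ref{second}) and $|\mathsf a|\le C/\tau$, its second derivatives are $O(g^{C\delta}\tau^{-2}(1+|U|)^k)$. Since $\E U=0$, we may subtract the affine part of $\Phi$ at $0$. The first derivatives then obey a bound of the same form.

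By (\ref{rho}), $U=U^0+\fe$, where $U^0$ is formed in the same way from $\Im\eps(z_x^0)/\pi$. By (\ref{deps}) and (\ref{stein}), for smooth $\psi$ of polynomial growth,
\[
\E\,U^0\psi(U^0)=\Sigma\,\E\nabla\psi(U^0)+\fe\,\big(\|\psi(U^0)\|_2+\|\nabla\psi(U^0)\|_2\big).
\]
Here $\Sigma$ is the covariance of the vector $U^1$ formed from a centred Gaussian process with covariance
\begin{equation}\label{cov}
\frac1{2\pi^2}\Re\sum_{p\ge0}\big(\eta+\hat\gamma_p+i(y-x)\big)^{-2}.
\end{equation}
Take $U^1$ independent of $U^0$ and differentiate $\E\Phi(\sqrt\lambda U^0+\sqrt{1-\lambda}\,U^1)$ in $\lambda$. This gives $\E\Phi(U)=\E\Phi(U^1)+\fe/\tau^2$.

Write the process (\ref{cov}) as an independent sum $X_0'+X_\tau'$, where $X_0'$ corresponds to $p=0$. The zero mode cancels the second term of the kernel exactly.

\begin{lemma}\label{l:cauchy}
For every smooth deterministic $\theta$,
\[
\E\,\Phi[\theta+\pi X_0]=\det\Big\{\frac{\sin(\theta_{x_j}-\theta_{x_i})}{\pi(x_j-x_i)}\Big\}.
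\]
\end{lemma}

\begin{proof}
Let $\Xi$ be the circularly symmetric complex Gaussian process with $\E\,\Xi'(x)\overline{\Xi'(y)}=-(x-y+i\eta)^{-2}$. We may take $\pi X_0=\Im\Xi$. Write $\Xi^+=\Xi$ and $\Xi^-=\overline\Xi$. After conjugation by $e^{\Re\Xi}$, the kernel $K_{\theta+\pi X_0}$ becomes
\[
\frac i{2\pi}\sum_{\sigma,\sigma'=\pm}\sigma\,
\frac{e^{i\sigma\theta_x-i\sigma'\theta_y}\,e^{\Xi^\sigma(x)-\Xi^{\sigma'}(y)}}{y-x+i(\sigma'-\sigma)\eta/2}.
\]
Take distinct row points $x_i$ and column points $y_j$, with charges $q=1$ and $q=-1$ respectively. Expand the determinant over the signs of the rows and columns. The integral over $\psi$ keeps only the terms with equally many plus signs among rows and among columns.

Each such term contains a Cauchy determinant. By Cauchy's formula, it equals the same determinant with the entries $\sigma\neq\sigma'$ set to zero, multiplied by
\[
\prod\big(1+(v-v')/i\eta\big)^{qq'}.
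\]
The product runs over points $v$ with sign $+$ and points $v'$ with sign $-$. The charges of each sign sum to zero, so the expectation of the exponentials of $\Xi^\pm$ is the reciprocal of this product. Summing back gives the determinant of the kernel with $\sigma=\sigma'$ only. Now let $y_j\to x_j$.
\end{proof}

\subsection{End of the proof}

For a density $\varrho$ and a process $Y$, let $\mathsf D(\varrho,Y)$ be the expectation of the determinant in Lemma \ref{l:cauchy} with $\theta'=\pi(\varrho+Y')$. We have shown that $\E F_\phi(H^\tau)$ is the integral of $\phi\,\mathsf D(\bar\varrho_\tau,X_\tau)$, up to $\fe/\tau^2$. The average over $v$ has been removed here, because $\mathsf D$ varies under translations on a scale larger than $g^{2\delta}$.

Let $\hat X$ be $X_\tau$ with $\eta=0$. The covariances of their derivatives differ by $O(\tau/g^3)$. By (\ref{second}) and Gaussian interpolation, replacing $X_\tau$ by $\hat X$ costs $O(\tau/g^3)=O(g^{-2-\delta})$.

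Put $\varrho^*=\sum b_i\bar\varrho_{\tau_i}$. We have $\sum b_i=1$, and $\bar\varrho_{\tau_i}-\varrho^*=\fe/\tau$ by (\ref{rho}). Taylor's formula, (\ref{second}) and Lemma \ref{l:ext} give
\begin{equation}\label{fin}
\int\phi\,r_k=\int\phi\,\mathsf D(\varrho^*,\hat X)+\fe/\tau^2+O(g^{-2-\delta}).
\end{equation}
For $k=1$ the last error is absent. Taking for $\phi$ translates of $\chi$ and using the smoothness of $r_1$ and $\varrho^*$, we get $r_1=\varrho^*+\fe/\tau^2$ pointwise. In particular $r_1=\rho(E)+\fe$. By Lemma \ref{l:shift}, the change of variable $\xi(x)=\int_0^xr_1$ turns $\varphi(\cdot-\xi^0)$ into a test function whenever $|\xi_i^0|\le g^{1+\delta}$.

By (\ref{rho}), $|(\varrho^*)''|+|(\varrho^*)'|^2=\fe/\tau^2$. Hence
\[
\frac{\xi(y)-\xi(x)}{(y-x)\sqrt{r_1(x)r_1(y)}}=1+\frac{\fe\,(1+s^2)}{\tau^2}.
\]
So after division by $\sqrt{r_1(x_i)r_1(x_j)}$, the entries of $\mathsf D(\varrho^*,\hat X)$ become those of (\ref{Rk}) with $\hat X(x(\xi))$ in place of $X(\xi)$. The errors are $\fe(1+|s|)/\tau^2$, times $1+\sup|\hat X'|$. The covariance of $d\hat X/d\xi$ differs by $\fe/g^2$ from
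\[
\E X'(\xi)X'(\xi')=\frac1{2\pi^2}\Re\sum_{p\ge1}\big(\gamma_p+i(\xi-\xi')\big)^{-2}.
\]
One more Gaussian interpolation gives (\ref{main}) with error $O(g^{-2-c_1+C\delta}+g^{-2-\delta})$. Choose $\delta$ small and $c=\delta$. $\square$

\medskip
Corollary \ref{c:1} follows from (\ref{fin}), since $\varrho^*\to\rho(E)$ and $\hat X'\to0$. On bounded sets the covariance of $X'$ is $a/2\pi^2+O(g^{-4})$, so Taylor expansion of (\ref{Rk}) gives (\ref{KM}). For $k=2$, write $\sin^2=(1-\cos2\cdot)/2$ in (\ref{Rk}) and use (\ref{X}) to obtain (\ref{AA}).

\section{Proof of Proposition \ref{p:1}}\label{s:5}

Fix a small $\nu>0$. In this section $Y\preceq y$ means $\|Y\|_p\le M^{C\nu}y$ for the exponents $p$ under discussion. Here $M$ is the current scale and $C$ does not depend on $\nu$. We consider times $s\le t$, with $M_t\ge M_0(\nu)$. Quantities without a time index are taken at time $s$. By (\ref{A1}), each dyadic range of $r$ contains $O(\log(1/r))$ dyadic ranges of $h$. Hence, for fixed $\alpha>0$ and $r_*\le r_t$,
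\begin{equation}\label{sum}
\int_0^t\mathbf 1_{r\le r_*}M^{C\nu}r^\alpha\,\frac{ds}h\le r_*^{\alpha-C'\nu}.
\end{equation}

The row sums and the column sums of $T$ both equal $w_j=\Tr P_jGG'=(m_j-m_j')/(\zeta-\zeta')$. Those of $\Theta$ equal $w^0=(m-m')/(\zeta-\zeta')$. Put
\[
\tilde w=w-w^0,\qquad\tilde\cE=\cE-\mathrm{diag}\,\tilde w,\qquad\cA=\mathrm{diag}\,w-T .
\]
We consider together the three pairs $(m,m')$, $(m,\bar m)$, $(m',\bar m')$, and call the last two \emph{diagonal}. For a diagonal pair $T_{jk}\ge0$. The entries $|T_{jk}|$ of the first pair are bounded by the sum of an entry $jk$ and an entry $kj$ of the diagonal ones.

\begin{lemma}\label{l:T}
Let $1000/\nu\le Q\le4M_t^\nu$ and $h_t'\asymp h_t$. Suppose that for all $s\le t$, all $p\le K_0(\nu)Q$, and all three pairs,
\begin{equation}\label{apr}
\Psi_a\preceq r^{1/2},\qquad\eps_a\preceq r^{2/3},\qquad h\tilde w_a\preceq r^{2/3}.
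\end{equation}
Then there is an event $\mathcal B$ with $\mathbb P(\mathcal B)\le r_t^{\cc^2Q/5}$ such that $\|\mathbf 1_{\mathcal B^c}\cE_{ab}(t)\|_{Q/2}\le r_t^{1+\cc}$.
\end{lemma}

\begin{proof}
\emph{Step 1: stopping.} Let $\sigma$ be the first time at which $(V^{-2}\sum|\cE_{jk}|^Q)^{1/Q}$ reaches $r^{1+\cc}$ for one of the pairs. Until Step 6 we work on $\{s\le\sigma\}$. Let $n_j$ be the largest value of $(V^{-1}\sum_k(|\cE_{jk}|^Q+|\cE_{kj}|^Q))^{1/Q}$ over the three pairs.

Call a site $j$ \emph{exceptional} if $n_j>M^{2\nu}r^{1+\cc}$, or if one of the quantities in (\ref{apr}), or the $S$-average of its modulus, exceeds its bound at $j$ by a further factor $M^\nu$. By Markov's inequality with exponent $1000/\nu$, the fraction of exceptional sites is $O(M^{-1000})$ in $L^{8Q}$. This determines $K_0$. The same holds for the fraction of pairs $j,k$ with $|\cE_{jk}|>M^\nu r^{1+\cc}$.

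Exceptional sites are negligible in all sums below, for the following reason. In bounds homogeneous in $f$ we normalize $\cL(f)\le h^2$. After subtracting a constant we then have $|f_j|\le Ch$, by (\ref{A3}). Thus $\|[F,G]\|\le C$ and $\hs{P_j[F,G]}^2\le Ch|m_j|$. Multiply a sum by the power of $h$ that appears in the denominator of its asserted bound. By these inequalities and (\ref{ward}), each summand is then at most $V^{-1}M^5$ times a product of factors controlled by (\ref{apr}); for a sum over pairs, $V^{-1}$ becomes $V^{-2}$. By the Cauchy--Schwarz inequality, the exceptional terms contribute $O(M^{-100})$ in $L^Q$. We omit them. All other summation sites obey pathwise bounds, and the sites $a,b$ are handled by H\"older's inequality.

\emph{Step 2: row sums.} Call $j,k$ \emph{near} if $|j-k|\le M^\nu\ell$, and \emph{far} otherwise. Since $V/\ell^d\le M$, H\"older's inequality gives $h\sum_{k\text{ near}}|\cE_{jk}|\le M^{C\nu}n_j/r$. By (\ref{A2}), $h\sum_{k\text{ far}}|\Theta_{jk}|\le CM^{-\delta}$; here we use that far pairs exist only if $M\ge g$. For a diagonal pair,
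\[
\sum_{k\text{ far}}T_{jk}=\tilde w_j+\sum_{k\text{ far}}\Theta_{jk}-\sum_{k\text{ near}}\cE_{jk}.
\]
The same holds for columns. By positivity, for all three pairs,
\begin{equation}\label{row}
h\sum_k(|\cE_{jk}|+|\cE_{kj}|)\le M^{C\nu}\big(n_j/r+h\max|\tilde w_j|+M^{-\delta}\big).
\end{equation}
This is at most $M^{C\nu}r^{\cc}$ at non-exceptional sites.

\emph{Step 3: two It\^o formulas.} By (\ref{ito}), $dT=TST\,ds+d\cN$. With $B=P_b+F$,
\[
e_a\cdot d\cN(e_b+f)=\Tr(\beps\,ds-d\cH)\,GBG'P_aG+\Tr(\beps'ds-d\cH)\,G'P_aGBG'.
\]
Suppose that $|f_j|\preceq hr_t$. By (\ref{ward}),
\[
\hs{GBG'P_a}^2\preceq(r^{3/2}+r_t^2)/h,\qquad\hs{P_aGP_l}^2\preceq r,\qquad\hs{P_aG\beps}^2\preceq r^{4/3}/h .
\]
The second trace is treated in the same way. Hence
\begin{equation}\label{N}
e_a\cdot d\cN(e_b+f)\ \text{ has drift }\preceq r_tr^{1/3}/h\ \text{ and variation rate }\preceq r_t^2r^{1/2}/h .
\end{equation}
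The same bounds hold for $f'\cdot d\cN e_b$.

For two extended vectors we need a cancellation. Write $\mathrm d=[F,\cdot]$ and $\mathrm d'=[F',\cdot]$, so that $f'\cdot\cA f=\Tr F'(\mathrm dG)G'$. Since $\mathrm dG=G[\cH,F]G$ and $GG'=G'G$,
\begin{equation}\label{comm}
\mathsf Z:=G(\mathrm dG')G=G'(\mathrm dG)G'=\frac{G'FG-GFG'}{\zeta-\zeta'} .
\end{equation}
Replacing $G$ by $G-GYG$ changes $f'\cdot\cA f$, to first order, by $\Tr Y(G\,\mathrm dG'\,\mathrm d'G+\mathsf ZF')$. Replacing $G'$ by $G'-G'YG'$ changes it by $\Tr Y(\mathrm d'G'\,\mathrm dG\,G'-F'\mathsf Z)$. So its martingale part is
\begin{equation}\label{mart}
\Tr d\cH\,\big(G\,\mathrm dG'\,\mathrm d'G+\mathrm d'G'\,\mathrm dG\,G'-\mathrm d'\mathsf Z\big).
\end{equation}
By (\ref{comm}), the terms with $\beps,\beps'$ give the drift
\[
-\Tr\beps\,G\,\mathrm dG'\,\mathrm d'G-\Tr\beps'\,\mathrm d'G'\,\mathrm dG\,G'-((S\tilde w)f')\cdot(\cA-\cA^T)f .
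\]
Put $\Gamma_k=\sum_jT_{jk}(f_j'-f_k')(f_j-f_k)$ and $\mathsf b_w(f)_k=\sum_lS_{kl}w_l(f_l-f_k)$. The term $TST$ gives the drift
\begin{multline*}
(f'f)\cdot TSw-f'\cdot TSTf=(Sw)\cdot\Gamma+\tfrac12\sum S_{jk}w_jw_k(f_j'-f_k')(f_j-f_k)\\
+(\cA^Tf')\cdot\mathsf b_w(f)+\mathsf b_w(f')\cdot\cA f-f'\cdot\cA S\cA f+((Sw)f')\cdot(\cA-\cA^T)f .
\end{multline*}
In the sum of the two drifts, the terms with $\cA-\cA^T$ combine to $w^0f'\cdot(\cA-\cA^T)f$. Also $\sum\Gamma_k=f'\cdot(\cA+\cA^T)f$ and $dw^0/ds=(w^0)^2$. Therefore $\tilde T=w^0-\cA=\Theta+\tilde\cE$ satisfies $d\tilde T=\tilde TS\tilde T\,ds+d\tilde\cN$. The process $-f'\cdot\tilde\cN f$ has martingale part (\ref{mart}) and drift
\begin{multline*}
-\Tr\beps\,G\,\mathrm dG'\,\mathrm d'G-\Tr\beps'\,\mathrm d'G'\,\mathrm dG\,G'+(S\tilde w)\cdot\Gamma\\
+\tfrac12\sum S_{jk}\big(w_jw_k-(w^0)^2\big)(f_j'-f_k')(f_j-f_k)+(\cA^Tf')\cdot\mathsf b_{\tilde w}(f)+\mathsf b_{\tilde w}(f')\cdot\cA f .
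\end{multline*}
Every term now contains an increment of $f$ and an increment of $f'$.

Put $\cQ(f)=\hs{[F,G]}^2+\hs{[F,G']}^2+\cL(f)/h^2$. Up to factors $M^{C\nu}$, the squared $\ell^2$ norms of $\cA f$ and $\cA^Tf$ are at most $\cQ(f)/h$. That of $\mathsf b_{\tilde w}(f)$ is at most $r^{4/3}\cQ(f)/h$, because $h\le W$. In the first two terms of (\ref{mart}) use $\|P_kG\|^2\le C\Psi_k/h$. In the third use $\hs{P_k\,\mathrm d'\mathsf Z\,P_l}^2\le C|f_k'-f_l'|^2\Psi_k\Psi_l\hs{\mathrm dG'}^2/h^2$. We obtain, pathwise and up to factors $M^{C\nu}$,
\begin{equation}\label{Nt}
f'\cdot d\tilde\cN f\ \text{ has drift }\le\frac{r^{2/3}}h\sqrt{\cQ(f)\cQ(f')}\ \text{ and variation rate }\le\frac{r^{1/2}}h\cQ(f)\cQ(f').
\end{equation}

\emph{Step 4: Dirichlet forms.} Put $\cD(f)=\sum|\cE_{jk}||f_j-f_k|^2$, so that $\cD(f)\le C\cQ(f)$. We have $(\tilde\cE f)_j=\sum_k\cE_{jk}(f_k-f_j)$, and similarly for the transpose. By (\ref{row}),
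\begin{equation}\label{nl}
|f'\cdot\tilde\cE S\tilde\cE f|\le M^{C\nu}r^{\cc}h^{-1}\sqrt{\cD(f)\cD(f')} .
\end{equation}
Let $U_{ts}=I+(t-s)S\Theta_t$, so that $\partial_sU_{ts}=-S\Theta_sU_{ts}$. Take a diagonal pair and a real deterministic $f$, and put $f_s=U_{ts}f$. Since $d\Theta/ds=\Theta S\Theta$ and $\tilde\cE_0=0$,
\[
f\cdot\tilde\cE_tf=\int_0^tf_s\cdot(\tilde\cE S\tilde\cE\,ds+d\tilde\cN)f_s .
\]
The spectrum of $U_{ts}$ lies in $[0,h_s/h_t]$, so $\cL(f_s)/h_s^2\le\cL(f)/h_t^2$. Moreover,
\[
\hs{[F,G]}^2=\sum\Theta_{jk}(f_j-f_k)^2-2f\cdot\tilde\cE f\le C\cL(f)/h^2-2f\cdot\tilde\cE f .
\]
Let $q_*$ be the supremum of $h^2\|\mathbf 1_{s\le\sigma}\cQ(f)\|_Q/\cL(f)$ over $s\le t$ and nonconstant deterministic $f$. It is finite. Apply the last two displays with every final time up to $t$. Then (\ref{sum}), (\ref{Nt}), (\ref{nl}) and the Burkholder inequality, whose constant is $C\sqrt Q$, give $q_*\le C+r_t^{\cc-C\nu}q_*$. So $q_*\le C$. Inserting this bound again, we get in $L^Q$
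\begin{equation}\label{dir}
\cQ(f)\preceq\cL(f)/h^2,\qquad\text{and}\qquad\bar f\cdot\tilde\cE f\preceq r^{\cc}\cL(f)/h^2\ \text{ for diagonal pairs}.
\end{equation}
These extend to complex $f$ by polarization.

\emph{Step 5: the entries.} Now take any of the three pairs, and put $f=(t-s)S\Theta_te_b$ and $f'=(t-s)S\Theta_te_a$. Let $\nabla$ be the lattice gradient. By (\ref{A2}), (\ref{A3}) and the eigenfunction expansion,
\begin{equation}\label{f}
|f_j|\preceq hr_t,\quad\cL(f)\preceq h^2r_t,\quad\sum|\nabla f|^2\preceq\frac{h^2r_t}{h_t+\beta},\quad\sum|f_j-\av f|^2\preceq\frac{Vh^2r_t}{M_t+g}.
\end{equation}
Consider $I_s=e_a\cdot\cE e_b+e_a\cdot\cE f+f'\cdot\cE e_b+f'\cdot\tilde\cE f$. We have $I_0=0$, $I_t=\cE_{ab}(t)$ and $\partial_sf=-S\Theta(e_b+f)$. Therefore
\begin{align*}
dI={}&e_a\cdot d\cN(e_b+f)+f'\cdot d\cN e_b+f'\cdot d\tilde\cN f+\big((\tilde wf')\cdot S\Theta e_b+(\tilde wf)\cdot S\Theta e_a\big)ds\\
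&+\big(e_a\cdot\cE S\cE(e_b+f)+f'\cdot\cE S\cE e_b\big)ds+f'\cdot\tilde\cE S\tilde\cE f\,ds .
\end{align*}
By (\ref{sum}), (\ref{N}), (\ref{Nt}), (\ref{dir}) and (\ref{f}), the first line integrates to $O(r_t^{5/4-C\nu})$.

For the next terms, note that $|(S\cE e_b)_j|\le M^\nu n_b$ outside a fraction $M^{-\nu Q}$ of the sites. Also $|(S\cE f)_j|\preceq r_tr^{\cc}$ by (\ref{row}). Applying (\ref{row}) to the row $a$, and arguing symmetrically for $f'\cdot\cE S\cE e_b$, we bound these terms by $M^{C\nu}r_tr^{2\cc}/h$. This bound holds in $L^Q$ if $a,b$ are independent, because the averages over $a$ and $b$ factorize. It holds in $L^{Q/2}$ in general.

For the last term we claim that
\begin{equation}\label{D}
\cD(f)\preceq r_t\Big(r^{\cc}\,\frac{h+\beta}{h_t+\beta}+M_t^{-\delta}\Big).
\end{equation}
Indeed, the near pairs contribute at most $M^{C\nu}r^{1+\cc}\ell^{d+2}\sum|\nabla f|^2$, which gives the first term. By (\ref{A2}) and (\ref{f}), the sum of $|\Theta_{jk}||f_j-f_k|^2$ over far pairs is $\preceq r_t\tau/(M_t+g)\le r_tM_t^{-\delta}$, up to a negligible term. For a diagonal pair,
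\[
\sum_{\rm far}T_{jk}|f_j-f_k|^2=\sum_{\rm far}\Theta_{jk}|f_j-f_k|^2-\sum_{\rm near}\cE_{jk}|f_j-f_k|^2-2\Re\,\bar f\cdot\tilde\cE f .
\]
Now (\ref{dir}) and positivity prove (\ref{D}) for all three pairs.

If $r\ge r_t^{1+\cc/2}$, then $h\le1/r\le r_t^{-\cc/2}(h_t+\beta)$, and (\ref{D}) gives $\cD(f)\preceq r_t^{1+\cc/2}$. For smaller $r$ we use $\cD(f)\preceq r_t$. By (\ref{nl}) and (\ref{sum}), the last term integrates to $O(r_t^{1+\cc+\cc^2/2-C\nu})$. Altogether,
\begin{equation}\label{ent}
\|\mathbf 1_{t\le\sigma}\cE_{ab}(t)\|_p\le r_t^{1+\cc+\cc^2/3},
\end{equation}
with $p=Q$ for independent $a,b$ and $p=Q/2$ in general. The same holds at every earlier time.

\emph{Step 6: removing the stopping time.} Divide $[0,t]$ into intervals $[t_i,t_{i+1}]$ on which $h$ changes by at most a factor two. There $U_s:=U_{st_i}$ and $U_s^{-1}=I-(s-t_i)S\Theta_{t_i}$ have bounded absolute row and column sums, and
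\[
d(U_s^{-1}\cE U_s^{-1})=U_s^{-1}(\cE S\cE\,ds+d\cN)U_s^{-1}.
\]
Use (\ref{ent}) at $t_i$, the bounds above with $f=f'=0$, and the maximal inequality. The supremum over the interval of the stopped norm from Step 1 is then at most $r_{t_i}^{1+\cc+\cc^2/4}$ in $L^Q$. So $\sigma$ lies in this interval with probability at most $(Cr_{t_i}^{\cc^2/4})^Q$. Sum over $i$ and take $\mathcal B=\{\sigma\le t\}$.
\end{proof}

\emph{Proof of Proposition \ref{p:1}.} The substitution $(t,m)\to(\lambda^2t,m/\lambda)$ preserves $h$ and, in law, multiplies $G$ by $1/\lambda$. So for the first two bounds we may assume $|m|=1$. Put $q=M^\nu$ and $K=4K_0$. We prove by downward induction on $M$ that, for the diagonal pair,
\begin{equation}\label{ind}
\|T_{aa}\|_q\le M^\nu r,\qquad\|\eps_a\|_{Kq}\le r^{2/3}.
\end{equation}

Suppose first that $h\ge W/B_0$, where $B_0$ is any constant. Then $\|G\|\le C/W$ and $r\asymp1/W$, which gives the first bound. In the equation for $\eps$ that follows from (\ref{ito}), the variation rate is $O(W^{-3})$ and the drift has $\ell^p$ operator norm $O(1/W)$. Gronwall's lemma gives $\|\eps_a\|_p\le C\sqrt p/W$, and hence the second bound.

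Now assume (\ref{ind}) at all scales above $(1+\sigma_0)M$, where $\sigma_0$ is a small constant. Apply (\ref{mono}) with a large constant $B=B(\nu)$, and sum over the dyadic heights above $Bh$. For $p$ up to any prescribed constant multiple of $q$, this gives $\Psi_a\preceq r^{1/2}$ and $\|\eps_a\|_p\le C_\nu$. Then (\ref{ibp}) with $\Phi=|Z_j|^{2p}/Z_j$ gives $Z_a\preceq r^{3/4}$.

Let $\eps'$ refer to $G^{(1+\sigma_0)}$. The resolvent and Ward identities give $|\eps_j|\le C\sigma_0+2|\eps_j'|$. Put $p=Kq$, $p'=(1+\sigma_0)^\nu p$, $1/P=1/p-1/p'$ and $y=\|\eps_a\|_p$. By (\ref{dyson}),
\[
y\le M^{C\nu}r^{3/4}+C\sigma_0y+C\|\eps_a'\|_{p'}\|\eps_a\|_P .
\]
The ratio $P/p$ is a constant. Interpolation between $p$ and $2P$ gives $\|\eps_a\|_P\le C_\nu y^\alpha$ with a constant $\alpha\in(0,1)$. Hence $y\le2M^{C\nu}r^{3/4}+C_\nu r^{2/3}y^\alpha$, and so $y\le r^{2/3}$.

Thus (\ref{apr}) holds at all scales above $M$ for $m'=\bar m$, since then $\tilde w=\Im\eps/\Im\zeta$. Apply Lemma \ref{l:T} with $Q=4q$ and $b=a$. On $\mathcal B$ use $\|T_{aa}\|_{2q}\le M^{C\nu}r$ and H\"older's inequality. With (\ref{A2}), this gives $\|T_{aa}\|_q\le Cr\log M$ and closes the induction.

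Since $\nu$ is arbitrary, the first two assertions follow. For a general pair, $\tilde w$ is a divided difference of $\eps$ in $\zeta$. So (\ref{apr}) holds, by Cauchy's formula (with a smaller $\vartheta$) when $\zeta'$ is close to $\zeta$. Lemma \ref{l:T} with a large fixed $Q$ gives the third assertion. $\square$

\section{Proof of Proposition \ref{p:2}}\label{s:6}

We may assume that $\alpha$ is small and $\Im m,\Im m'>0$. Put
\[
M_1=g^{1-\alpha},\quad y_0=g^{-1+2\alpha/3},\quad\Gamma_a=\hs{|G|^{1/2}P_a^\circ|G'|^{1/2}},\quad y=\Tr P_a^\circ\Im G\,P_a^\circ\Im G' .
\]
Let $\eps_a^\circ=\Tr P_a^\circ G$. We prove $\Gamma_a^2+|\eps_a^\circ|^2\prec y_0$ by lowering the scale in finitely many steps, for all $\vartheta$ at each step.

It suffices to bound $y$ instead of $\Gamma_a^2$. To see this, apply the last inequality of (\ref{mono}) to $G$ and $G'$, stopping when the scale reaches $g^{3/c_0}$ or when $h\asymp W$. Here $c_0$ is as in (\ref{A1}). There are $O(\log g)$ terms. The top resolvent satisfies $\||G^{(2^I)}|^{1/2}P_a\|^2\prec1/g$ and $\Psi_a^2\prec1/g$, while $\Tr P_a\Im G^{(2^i)}\prec1$ for the others. So the terms that involve a top resolvent are $O_\prec(1/g)$.

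Let first $M,M'\ge M_1$. Then $\eps_a^\circ\prec M_1^{-2/3}$. If $M\asymp M'$, Proposition \ref{p:1} and (\ref{A3}) give $y\prec g^{-1}+M_1^{-1-\cc}\prec g^{-1}$. If $M'=BM$ with $B\ge1$, then (\ref{mono}) gives $y\prec B/g$. On the other hand, H\"older's inequality gives $y\prec(rr')^{1/2}\le C(M_1\min\{BM_1,g\})^{-1/2}$. Use the first bound for $B\le g^{2\alpha/3}$ and the second otherwise. In both cases $y\prec y_0$.

Suppose now that the claim holds for $M,M'\ge M_2$, where $M_2\le M_1$. Put $\lambda=g^{\alpha/12}$ and consider scales above $\max\{M_2/\lambda,g^\alpha\}$. By (\ref{mono}), $\Gamma_a\prec\lambda y_0^{1/2}$ there. We run (\ref{ito}) from the time at which the smaller scale $M$ equals $M_1$. Then $r\asymp1/M$. Exceptional sites are discarded as in Section \ref{s:5}, now with $\prec$ and with fraction $O(g^{-D})$.

For a matrix $Y=|G|^{1/2}B|G|^{1/2}$, the bounds (\ref{ward}) give
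\begin{equation}\label{var}
\sum S_{kl}\hs{P_kYP_l}^2\le\sum_k(S\Psi)_k\hs{P_k|G|^{1/2}B}^2\prec M^{-1/2}\hs B^2/h .
\end{equation}
We have $d\eps_a^\circ=\Tr(\beps\,ds-d\cH)GP_a^\circ G$. Here $\hs B=\Gamma_a$, taken with $G'=G$. The drift is at most $\hs{\beps G}\,\Gamma_a\prec M^{-1/6}\Gamma_a/h$. Hence
\[
\eps_a^\circ\prec M_1^{-2/3}+\lambda y_0^{1/2}M^{-1/6}\prec y_0^{1/2}.
\]
By the resolvent identity, and Cauchy's formula when $\zeta'$ is close to $\zeta$, it follows that $\Tr P_a^\circ GG'\prec y_0^{1/2}/h$ for either choice of half-planes.

The quantity $y$ is a combination of four traces $\Tr P_a^\circ GP_a^\circ G'$, with $G,G'$ possibly replaced by their adjoints. The variation of $G$ gives $\Tr(\beps\,ds-d\cH)Y$ with $Y=GP_a^\circ G'P_a^\circ G$. In this case $B$ has trace norm at most $\Gamma_a^2$. By (\ref{var}) the variation rate is $O_\prec(M^{-1/2}\Gamma_a^4/h)$. Since $\sum_k|\Tr P_kY|\le C\Gamma_a^2/h$, the drift is $O_\prec(M^{-2/3}\Gamma_a^2/h)$. The variation of $G'$ obeys the same bounds.

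The remaining It\^o term is $\sum S_{kl}\Tr(P_kGP_a^\circ G')\Tr(P_lG'P_a^\circ G)$. Writing $P_k=P_k^\circ+V^{-1}I$, we bound it by
\[
C\sum_k\big(\Gamma_k^2\Gamma_a^2+V^{-2}|\Tr P_a^\circ GG'|^2\big)\prec(M\lambda^4y_0^2+y_0/M)/h .
\]
Integrating in time and using $M_1y_0=g^{-\alpha/3}$, we get
\[
y\prec y_0\big(1+\lambda^2M^{-1/4}+\lambda^4M_1y_0\big)\prec y_0 .
\]
After at most $12/\alpha$ steps we reach the scale $g^\alpha$. $\square$

\section{Appendix}

We list the deterministic bounds used above, for large $M$. Recall that $\beta\ge n$ if $d=1$ and $\beta\ge n^\kappa$ if $d=2$. Directly from the definitions, $r$ is nonincreasing in $h$, and for some $c_0=c_0(\kappa)>0$,
\begin{equation}\label{A1}
M^{-1}\le r\le M^{-c_0},\qquad r\le1/\min\{M,g\},\qquad h\le1/r\le h+\beta .
\end{equation}

By the Neumann series, $\Theta$ is dominated entrywise by the same matrix with $mm'$ replaced by $|mm'|$. Also $\cL=-(1-\tau/N)\beta\Delta+(\tau/V)(I-\Pi)$. So the dominating matrix is a massive lattice Green function plus a multiple of $\Pi$. The standard bounds for that Green function in $d=1,2$ give, for $h'\asymp h$,
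\begin{equation}\label{A2}
|\Theta_{jk}|\le Cr\log M\;e^{-|j-k|/C\ell}+C\min\{M^{-1},\tau M^{-2}\},\qquad\sum_k|\Theta_{jk}|\le C/h .
\end{equation}
The same entrywise bound holds for $(h+\cL)^{-1}$.

Let $\psi_p$ be orthonormal eigenvectors of $\Delta$, and hence of $\cL$ and $\Theta$. Let $\Theta(p)$ be the eigenvalues of $\Theta$. For $p\ge1$ we have $l_p\ge\beta\mu_p/2\ge g/CV$. The effective resistances of the grid are $O(n)$ for $d=1$ and $O(\log n)$ for $d=2$. Therefore
\begin{equation}\label{A3}
|\Theta(p)|\le\frac C{h+l_p},\qquad\sum_{p\ge1}\frac{|\psi_p(j)|^2}{l_p}\le\frac{C\log g}g,\qquad\max_{j,k}|f_j-f_k|^2\le C\cL(f).
\end{equation}

\end{document}
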